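\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{exam}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\FF}{\mathbb{F}_2}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\lk}{\mathrm{lk}}
\newcommand{\ch}{\mathrm{char}}

\begin{document}

\title{Algebraic shifting of complexes embeddable in spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Kalai and Sarkaria on algebraic shifting of
complexes embeddable in a sphere, for symmetric shifting and for exterior
shifting in characteristic $0$ or $2$. This determines the exterior algebraic
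shifted complexes of all simplicial spheres in these characteristics. In every
odd characteristic, we show that the exterior conjecture and the weak Lefschetz
property both fail for some simplicial $6$-sphere.
\end{abstract}

\maketitle

\section{Introduction}

Kalai's algebraic shifting replaces a simplicial complex $\Gamma$ by a shifted
complex with the same face numbers. The \textit{exterior} version
$\Delta^e(\Gamma)$ is defined over any infinite field $K$, and the
\textit{symmetric} version $\Delta^s(\Gamma)$ is defined in characteristic $0$
(see \S 2). For $n>d>0$, let $\Delta(n,d)$ be the symmetric shifted complex of
the boundary of a cyclic $d$-polytope with $n$ vertices. Kalai and Sarkaria
\cite[Conjecture 27]{K} conjectured that every complex $\Gamma$ with $n$
vertices which embeds in the sphere $S^{d-1}$ satisfies
\begin{equation}\label{KS}
\Delta(\Gamma)\subset\Delta(n,d),
\end{equation}
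where $\Delta$ stands for $\Delta^e$ or $\Delta^s$.

Murai \cite[Theorem 1.3]{M} proved (\ref{KS}) for strongly edge decomposable
complexes, with no restriction on $K$ in the exterior case; the symmetric case
also follows from Babson and Nevo \cite{BN}. Since then the two versions have
developed differently. For a simplicial sphere, the symmetric version is
equivalent to the strong Lefschetz property in characteristic $0$. This is now
known, by the work of Adiprasito \cite{A}, Papadakis and Petrotou \cite{PP},
Adiprasito, Papadakis and Petrotou \cite{APP}, and Karu and Xiao \cite{KX}. The
symmetric version for PL embeddable complexes follows, since they are
subcomplexes of simplicial spheres \cite{AP}. To our knowledge, the exterior
version has remained open even for boundaries of simplicial polytopes. In this
paper we determine the fields over which it holds.

We begin with the topological hypothesis that we use. Let $\Gamma$ be a
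simplicial complex on $[n]=\{1,\dots,n\}$. Its \textit{deleted join} $D(\Gamma)$
is the simplicial complex whose faces are
$$[F,G]=(F\times\{+\})\cup(G\times\{-\}),\qquad F,G\in\Gamma,\ F\cap G=\emptyset.$$
The involution $\tau[F,G]=[G,F]$ acts freely on $|D(\Gamma)|$. Let
$w\in H^1(|D(\Gamma)|/\tau;\FF)$ be the class of this double cover.

\begin{definition}
We say that $\Gamma$ is \textit{$d$-unobstructed} if $w^d=0$.
\end{definition}

This is the deleted join form of the vanishing of the mod $2$ van Kampen
obstruction. Recall that a $(d-1)$-dimensional complex is an
\textit{$\FF$-homology sphere} if the link of each face $\sigma$, including
$\sigma=\emptyset$, has the $\FF$-homology of $S^{d-1-|\sigma|}$.

\begin{exam}
If $\Gamma$ consists of three points, then $D(\Gamma)$ is a hexagon with the
antipodal action, so $\Gamma$ is not $1$-unobstructed. On the other hand, every
complex which embeds topologically in $S^{d-1}$, or in an $\FF$-homology
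$(d-1)$-sphere, is $d$-unobstructed (Proposition \ref{embed}).
\end{exam}

Our first result is the following.

\begin{theorem}\label{main1}
Let $n>d>0$ and let $\Gamma$ be a $d$-unobstructed complex on $[n]$. Then
$\Delta^s(\Gamma)\subset\Delta(n,d)$. If $\ch(K)$ is $0$ or $2$, then also
$\Delta^e(\Gamma)\subset\Delta(n,d)$. In particular, these inclusions hold for
every $\FF$-homology $(d-1)$-sphere on $[n]$, and for every complex on $[n]$
which embeds topologically in $S^{d-1}$.
\end{theorem}

Together with Murai's realization theorem \cite[Theorem 1.4]{M}, it gives the
characterization anticipated in \cite{M}.

\begin{cor}\label{charact}
Let $n>d>0$, and let $\Delta$ be $\Delta^s$, or $\Delta^e$ in characteristic $0$
or $2$. A shifted complex $\Sigma$ on $[n]$ is equal to $\Delta(\Gamma)$ for some
simplicial $(d-1)$-sphere $\Gamma$ if and only if $\Sigma$ is pure of dimension
$d-1$, $h_i(\Sigma)=h_{d-i}(\Sigma)$ for all $i$, and $\Sigma\subset\Delta(n,d)$.
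\end{cor}

Our second result shows that no other characteristic can be allowed.

\begin{theorem}\label{main2}
Let $p$ be an odd prime, $k\geq3$ and $d=2k+1$. There is a simplicial
$(d-1)$-sphere $\Sigma$, on $[N]$ say, such that the following hold over every
infinite field $K$ of characteristic $p$.
\begin{itemize}
\item[(i)] $\Delta^e(\Sigma)\not\subset\Delta(N,d)$;
\item[(ii)] for every Artinian reduction $A$ of $K[\Sigma]$ by a linear system of
parameters and every $\omega\in A_1$, the map $\omega:A_k\to A_{k+1}$ is neither
injective nor surjective.
\end{itemize}
\end{theorem}

Thus the exterior Kalai--Sarkaria conjecture is true over $K$ if and only if
$\ch(K)\in\{0,2\}$. We point out that Theorem I of the preprint \cite{APP}
asserts the hard Lefschetz property over every infinite field. Theorem
\ref{main2} (ii) contradicts that assertion in odd characteristic. It does not
affect the Lefschetz theorems for spheres in characteristics $0$ and $2$. None of
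these Lefschetz theorems is used in our proofs.

The proofs draw on several earlier ideas. Sarkaria \cite{Sa}, Nevo \cite{N} and
Wagner \cite{W} proposed to approach (\ref{KS}) through the van Kampen
obstruction. The use of an anisotropic quadratic form over a rational function
field of characteristic $2$ is due to Papadakis and Petrotou \cite{PP}, and
anisotropy for parameters on the moment curve was obtained in \cite{AHKKS}.
Crespo Ruiz and Santos \cite{CS} showed that rigidity and hyperconnectivity of
graphs agree on the moment curve. We extend their observation to all dimensions,
which connects the two kinds of shifting. We then construct an anisotropic form
directly from cycles in $D(\Gamma)$, so that no ambient triangulation and no
Poincar\'e duality algebra is needed.

In \S 2 we compare the exterior and symmetric face rings on the moment curve. In
\S 3 we collect the properties of unobstructed complexes. Theorem \ref{main1} and
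Corollary \ref{charact} are proved in \S 4, and Theorem \ref{main2} is proved in
\S 5.

\section{Algebraic shifting and the moment curve}

Let $K$ be an infinite field, $S=K[x_1,\dots,x_n]$ and
$E=\bigwedge\langle e_1,\dots,e_n\rangle$. For $F=\{i_1<\dots<i_m\}$ put
$x_F=x_{i_1}\cdots x_{i_m}$ and $e_F=e_{i_1}\wedge\dots\wedge e_{i_m}$, and use
the same notation for other families indexed by $[n]$. The face rings of a complex
$\Gamma$ on $[n]$ are
$$K[\Gamma]=S/(x_F:F\notin\Gamma)\quad\text{and}\quad
K\{\Gamma\}=E/(e_F:F\notin\Gamma).$$
We write $[i,j]=\{i,\dots,j\}$, which is empty if $i>j$.

We follow the conventions of \cite{K}; those of \cite{M} are obtained by
reversing the order of the vertices. Thus a complex is \textit{shifted} if
replacing a vertex of a face by a smaller vertex outside that face always gives a
face. Among monomials of the same degree, $u$ \textit{precedes} $v$ if $u$ has
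the larger exponent at the first variable where their exponents differ.

Let $\xi_1,\dots,\xi_n$ be a generic basis of $E_1$. Then $\Delta^e(\Gamma)$
consists of the sets $F$ such that, in $K\{\Gamma\}$, the monomial $\xi_F$ is not
a linear combination of preceding monomials in the $\xi_i$. The monomials in the
ideal $(\xi_1,\dots,\xi_j)$ precede all others, so
\begin{equation}\label{avoid}
\big|\{F\in\Delta^e(\Gamma):|F|=s,\ F\cap[j]=\emptyset\}\big|
=\dim_K\big(K\{\Gamma\}/(\xi_1,\dots,\xi_j)\big)_s.
\end{equation}
If $\ch(K)=0$ and $y_1,\dots,y_n$ is a generic basis of $S_1$, then
$\Delta^s(\Gamma)$ consists of the sets
$$\{i_1-m+1,\ i_2-m+2,\ \dots,\ i_m\},\qquad m\leq i_1\leq\dots\leq i_m\leq n,$$
such that, in $K[\Gamma]$, the monomial $y_{i_1}\cdots y_{i_m}$ is not a linear
combination of preceding monomials in the $y_i$. Both $\Delta^e(\Gamma)$ and
$\Delta^s(\Gamma)$ are shifted and have the same $f$-vector as $\Gamma$.

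Fix $n>d>0$. A $d$-subset $F\subset[n]$ is \textit{admissible} if $j\notin F$
implies $[j+1,d-j+2]\subset F$ for all $j\in[n]$. Kalai \cite{Kd} showed that the
facets of $\Delta(n,d)$ are the admissible sets. For $0\leq k<\frac d2$ and
arbitrary linear forms $\xi_i\in E_1$ and $y_i\in S_1$, define
\begin{align*}
Q^e_k(\Gamma;\xi)&=\big(K\{\Gamma\}/(\xi_1,\dots,\xi_{k+1},\
\xi_{k+2}\wedge\dots\wedge\xi_{d-k+1})\big)_{d-k},\\
Q^s_k(\Gamma;y)&=\big(K[\Gamma]/(y_1,\dots,y_d,\ y_{d+1}^{d-2k})\big)_{d-k}.
\end{align*}
The next criterion goes back to Kalai \cite{Kd,K}. We include a proof because our
complexes need not be Cohen--Macaulay.

\begin{lemma}\label{criterion}
Suppose $\dim\Gamma\leq d-1$. If $Q^e_k(\Gamma;\xi)=0$ for generic $\xi$ and all
$0\leq k<\frac d2$, then $\Delta^e(\Gamma)\subset\Delta(n,d)$. The same statement
holds for $Q^s_k$ and $\Delta^s$.
\end{lemma}

\begin{proof}
Suppose that $F\in\Delta(\Gamma)\setminus\Delta(n,d)$. Enlarge $F$ to a $d$-set
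$F'$ by adding the smallest elements of $[n]\setminus F$, and let $k+1$ be the
smallest element of $[n]\setminus F'$. Since $F'$ is not admissible, we have
$[k+2,d-k+1]\not\subset F'$. In particular $k<\frac d2$. All added elements lie
in $[k]$, so $F'\setminus[k]$ is a face of $\Delta(\Gamma)$. It is a
$(d-k)$-subset of $[k+2,n]$ which does not contain $[k+2,d-k+1]$. Since
$\Delta(\Gamma)$ is shifted, it follows that
$$T=[k+2,d-k]\cup[d-k+2,d+2]\in\Delta(\Gamma).$$

In the exterior case, every monomial of degree $d-k$ in the ideal defining
$Q^e_k$ precedes $\xi_T$. Hence $\xi_T$ is nonzero in $Q^e_k(\Gamma;\xi)$. In the
symmetric case, $T$ corresponds to $y_{d+1}^{d-2k-1}y_{d+2}^{k+1}$, and every
monomial of degree $d-k$ in the ideal defining $Q^s_k$ precedes it. Hence
$Q^s_k(\Gamma;y)\neq0$.
\end{proof}

\begin{rem}\label{special}
Each of $Q^e_k$, $Q^s_k$, and each graded component of the quotient of a face
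ring by linear forms, is the cokernel of a matrix whose entries are integer
polynomials in the coefficients of the forms. Its dimension is therefore smallest
for generic forms. If it vanishes for some forms over a field of characteristic
$2$, then a minor whose size is the number of rows has an odd coefficient. It then
vanishes for generic forms over every infinite field of characteristic $0$ or $2$.
\end{rem}

Now let $t_1,\dots,t_n\in K$ be distinct. For $j\geq0$ and $F\subset[n]$ set
$$\theta_j=\sum_{i=1}^nt_i^jx_i,\qquad \varphi_j=\sum_{i=1}^nt_i^je_i,\qquad
V(F)=\prod_{i,i'\in F,\ i<i'}(t_{i'}-t_i).$$
Let $A=K[\Gamma]/(\theta_0,\dots,\theta_{d-1})$ and, for $0\leq m\leq d$, let
$$B_m=\big(K\{\Gamma\}/(\varphi_0,\dots,\varphi_{d-m})\big)_m.$$
Multiplication by $\varphi_{d-m+1}$ induces a map $B_{m-1}\to B_m$. The following
statement holds in every characteristic. For $m=2$ it is the comparison of
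\cite{CS}; the reduction to squarefree monomials in its proof is standard
(see \cite{L}).

\begin{proposition}\label{compare}
For $0\leq m\leq d$, the assignment $e_F\mapsto V(F)x_F$ induces an isomorphism
$\psi_m:B_m\to A_m$. For $m\geq1$ and $b\in B_{m-1}$ one has
$$\psi_m(\varphi_{d-m+1}\wedge b)=(-1)^{m-1}\theta_d\,\psi_{m-1}(b).$$
In particular,
$Q^e_k(\Gamma;\varphi_0,\dots,\varphi_d)\cong Q^s_k(\Gamma;\theta_0,\dots,\theta_d)$
for $0\leq k<\frac d2$.
\end{proposition}

\begin{proof}
For $P\in K[\lambda]$ write $\theta_P=\sum_iP(t_i)x_i$. Thus $\theta_P=0$ in $A$
if $\deg P<d$. Let $|G|=m-1$. The assignment sends $e_i\wedge e_G$ to
$V(G)\prod_{g\in G}(t_g-t_i)\,x_ix_G$ for every $i\in[n]$. Hence it sends
$\varphi_j\wedge e_G$ to
$$V(G)\,x_G\,\theta_P,\qquad\text{where }P=\lambda^j\prod_{g\in G}(t_g-\lambda).$$
In $A$ this is $0$ for $j\leq d-m$, and it is $(-1)^{m-1}V(G)x_G\theta_d$ for
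$j=d-m+1$. So $\psi_m$ is well defined and satisfies the stated formula.

Next we claim that, modulo $\theta_0,\dots,\theta_{d-1}$, a monomial of degree
$m\leq d$ with support $G$ is a linear combination of squarefree monomials whose
supports contain $G$. If the monomial is not squarefree, write it as $x_v\mu$,
where $v\in G$ and $\mu$ has support $G$. Choose $P$ of degree less than $|G|$
with $P(t_v)=1$ and $P(t_g)=0$ for $g\in G\setminus\{v\}$. Then
$$x_v\mu=\theta_P\,\mu-\sum_{i\notin G}P(t_i)x_i\mu,$$
and the claim follows by descending induction on $|G|$.

By the claim, $\psi_m$ is surjective. If $\Gamma$ is the full simplex on $[n]$,
then $A_m$ and $B_m$ both have dimension $\binom{n-d+m-1}{m}$, so $\psi_m$ is
bijective. For general $\Gamma$, the space $B_m$ is obtained from that of the
simplex by factoring out the $e_F$ with $|F|=m$ and $F\notin\Gamma$. By the claim,
$A_m$ is obtained by factoring out the corresponding $x_F$. Since $V(F)\neq0$,
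the map $\psi_m$ is again bijective.

Finally, the two spaces in the last statement are the cokernels of
$\varphi_{k+1}\wedge\dots\wedge\varphi_{d-k}:B_k\to B_{d-k}$ and
$\theta_d^{d-2k}:A_k\to A_{d-k}$, and these maps correspond up to sign.
\end{proof}

\section{The deleted join}

In this section and the next, a complex on $[n]$ need not contain every
singleton, so that links are again complexes on $[n]$. In this section,
coefficients are in $\FF$ unless stated otherwise.

Let $Y$ be a cell complex with a free cellular involution $\tau$. We identify
cochains of $Y/\tau$ with invariant cochains of $Y$. The exact sequence
\begin{equation}\label{transfer}
0\longrightarrow C^*(Y/\tau)\longrightarrow C^*(Y)
\xrightarrow{\,1+\tau\,}C^*(Y/\tau)\longrightarrow0
\end{equation}
gives the Gysin sequence, whose connecting map is multiplication by the class $w$
of the double cover. If $H^j(Y)=0$ for all $j\geq d$, then
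$w:H^j(Y/\tau)\to H^{j+1}(Y/\tau)$ is injective for all $j\geq d$. Hence, for
finite dimensional $Y$,
\begin{equation}\label{gysin}
H^j(Y)=0\text{ for all }j\geq d\quad\Longrightarrow\quad H^d(Y/\tau)=0.
\end{equation}

We use the well-known description of $w^j$ by alternating simplices, which
originates in Ky Fan's lemma \cite{F}. Let $\alpha_j$ be the $j$-cochain of
$D(\Gamma)$ which takes the value $1$ on the faces
$$[\{v_0,v_2,v_4,\dots\},\{v_1,v_3,\dots\}]\qquad\text{with }v_0<v_1<\dots<v_j,$$
and the value $0$ on all other faces.

\begin{lemma}\label{fan}
One has $\delta\alpha_j=\alpha_{j+1}+\tau\alpha_{j+1}$ for $j\geq0$. A complex
$\Gamma$ is $d$-unobstructed if and only if $\alpha_d(c)=0$ for every
$\tau$-invariant $d$-cycle $c$ of $D(\Gamma)$. Here the coefficients of $c$ may
be taken in any fixed field of characteristic $2$.
\end{lemma}

\begin{proof}
Record a $(j+1)$-face by the sequence of its signs, in the order of the vertices.
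We count the deletions of one term which leave the sequence $+-+\cdots$. If the
sequence is alternating, there is exactly one. Otherwise it has two equal adjacent
terms. One of these two must be deleted, and both deletions give the same
sequence, so the count is even. This proves the formula.

Since $\alpha_0+\tau\alpha_0=1$, the formula and (\ref{transfer}) show
inductively that $\alpha_j+\tau\alpha_j$ represents $w^j$. An invariant chain has
the form $c=b+\tau b$, and it is a cycle exactly when the image $\bar b$ of $b$ in
the quotient is a cycle. In that case
$\langle w^d,\bar b\rangle=(\alpha_d+\tau\alpha_d)(b)=\alpha_d(c)$. Over a field,
a cohomology class is zero exactly when it vanishes on all cycles, and this is not
affected by extending the field.
\end{proof}

\begin{lemma}\label{link}
Let $\Gamma$ be $d$-unobstructed. Then $\dim\Gamma\leq d-1$, and
$\lk_\Gamma(\sigma)$ is $(d-|\sigma|)$-unobstructed for every $\sigma\in\Gamma$
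with $|\sigma|<d$.
\end{lemma}

\begin{proof}
If $W\in\Gamma$ and $|W|=d+1$, then $\sum_{F\subset W}[F,W\setminus F]$ is an
invariant $d$-cycle on which $\alpha_d$ takes the value $1$. This proves the first
statement.

For the second, it suffices to treat $\sigma=\{v\}$ and $d\geq2$. Being
unobstructed does not depend on the labels of the vertices, so we may assume
$v=n$. Let $c$ be an invariant $(d-1)$-cycle of $D(\lk_\Gamma(v))$. Replacing each
$[F,G]$ in $c$ by $[F\cup\{v\},G]+[F,G\cup\{v\}]$ gives an invariant $d$-cycle
$c'$ of $D(\Gamma)$. Then $\alpha_{d-1}(c)=\alpha_d(c')=0$, and Lemma \ref{fan}
applies.
\end{proof}

\begin{proposition}\label{embed}
Let $\Sigma$ be an $\FF$-homology $(d-1)$-sphere. Suppose that there is a
continuous map $g:|\Gamma|\to|\Sigma|$ under which disjoint faces have disjoint
images. Then $\Gamma$ is $d$-unobstructed.
\end{proposition}

\begin{proof}
Replace $\Sigma$ by an iterated barycentric subdivision. By compactness, we may
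assume that $g(x)$ and $g(y)$ lie in disjoint faces of $\Sigma$ whenever $x$ and
$y$ lie in disjoint faces of $\Gamma$. Then the join $g*g$ restricts to an
equivariant map $|D(\Gamma)|\to|D(\Sigma)|$. So it is enough to show that $\Sigma$
is $d$-unobstructed.

Filter the augmented chain complex of $D(\Sigma)$ by the size of $F$ in $[F,G]$.
The associated graded complex is the direct sum, over $F\in\Sigma$, of shifts of
the augmented chain complexes of the induced subcomplexes
$\{G\in\Sigma:G\cap F=\emptyset\}$. For $F\neq\emptyset$, this subcomplex is
acyclic by Alexander duality in $\Sigma$. Hence $D(\Sigma)$ has the same
$\FF$-homology as $\Sigma$, and (\ref{gysin}) gives $w^d=0$.
\end{proof}

\section{A quadratic form in characteristic two}

Fix $n>d>0$. We work over the rational function field $L=\FF(t_1,\dots,t_n)$,
with $\varphi_j$ and $V(F)$ as in \S 2. Let $C_m$ be the dual space of $E_m$,
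regarded as the space of $L$-valued functions on $m$-subsets of $[n]$. The
transpose of multiplication by $\varphi_j$ is
$$\partial_j:C_m\to C_{m-1},\qquad
(\partial_jz)(G)=\sum_{i\notin G}t_i^j\,z(G\cup\{i\}).$$
The operators $\partial_j$ commute and have square zero. The dual of
$L\{\Gamma\}_m$ consists of the functions \textit{supported on $\Gamma$}, that is,
vanishing on all nonfaces. This property is preserved by each $\partial_j$.

For $u\in C_{d+1}$ and $0\leq m\leq d+1$, put
$$u^{(m)}=\partial_{d-m}\cdots\partial_1\partial_0u\in C_m,$$
where $u^{(d+1)}=u$. We write $\hat u(F)=u^{(|F|)}(F)$. Since
$\varphi_0\wedge\dots\wedge\varphi_{s-1}=\sum_{|U|=s}V(U)e_U$, we have
\begin{equation}\label{hat}
\hat u(F)=\sum_{W\supset F,\ |W|=d+1}u(W)\,V(W\setminus F).
\end{equation}
Moreover $\partial_ju^{(m)}=0$ for $j\leq d-m$, and
$\partial_{d-m+1}u^{(m)}=u^{(m-1)}$. Thus, for $|F|\leq d$ and every monic
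$P\in L[\lambda]$ of degree $d-|F|$,
\begin{equation}\label{monic}
\sum_{i\notin F}P(t_i)\,\hat u(F\cup\{i\})=\hat u(F).
\end{equation}

Let $R(F,G)=\prod_{i\in F,\,j\in G}(t_i+t_j)$, and let $D$ be the deleted join of
the full simplex on $[n]$. For $u,v\in C_{d+1}$ define a $d$-chain of $D$ by
$$c(u,v)=\sum_{\substack{F\cap G=\emptyset\\|F|+|G|=d+1}}
\hat u(F)\,\hat v(G)\,R(F,G)\,[F,G].$$
It is bilinear in $u$ and $v$, and $\tau c(u,v)=c(v,u)$.

\begin{lemma}\label{cycle}
The chain $c(u,v)$ is a cycle.
\end{lemma}

\begin{proof}
Let $F,G$ be disjoint with $|F|+|G|=d$. The faces $[F\cup\{i\},G]$ contribute
$$\hat v(G)R(F,G)\sum_{i\notin F\cup G}\hat u(F\cup\{i\})\prod_{j\in G}(t_i+t_j)$$
to the coefficient of $[F,G]$ in the boundary. The product vanishes for $i\in G$,
so the sum may be taken over all $i\notin F$. The polynomial
$\prod_{j\in G}(\lambda+t_j)$ is monic of degree $d-|F|$. By (\ref{monic}), the
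contribution is $\hat u(F)\hat v(G)R(F,G)$. By symmetry the faces
$[F,G\cup\{i\}]$ contribute the same amount, and the total is $0$.
\end{proof}

The next identity is the main point of the proof.

\begin{proposition}\label{identity}
Let $r=\lceil\frac d2\rceil$. For every $u\in C_{d+1}$,
$$\alpha_d\big(c(u,u)\big)=\sum_{|F|=r}t_F\,\big(V(F)\,\hat u(F)\big)^2.$$
In particular, $\alpha_d(c(u,u))=0$ implies $u^{(r)}=0$.
\end{proposition}

\begin{proof}
By Lemmas \ref{fan} and \ref{cycle},
$$\alpha_d\big(c(u,v)\big)+\alpha_d\big(c(v,u)\big)
=(\alpha_d+\tau\alpha_d)\big(c(u,v)\big)=(\delta\alpha_{d-1})\big(c(u,v)\big)=0.$$
Hence the quadratic form $q(u)=\alpha_d(c(u,u))$ is additive. Let
$1_W\in C_{d+1}$ be the indicator function of a $(d+1)$-set $W$. By (\ref{hat})
and the equality $V(F)V(G)R(F,G)=V(F\cup G)$ for disjoint $F$ and $G$,
$$c(1_W,1_W)=V(W)\sum_{F\subset W}[F,W\setminus F].$$
So $q(1_W)=V(W)$, and therefore $q(u)=\sum_Wu(W)^2V(W)$.

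Now $V(W)=\det(t_i^j)_{i\in W,\,0\leq j\leq d}$. Expand this determinant along the
$r$ columns with odd $j$. In characteristic $2$, the minor with rows $F$ and
exponents $1,3,\dots,2r-1$ is $t_FV(F)^2$, and its complementary minor is
$V(W\setminus F)^2$. Thus
\begin{align*}
q(u)&=\sum_Wu(W)^2\sum_{F\subset W,\ |F|=r}t_F\,V(F)^2\,V(W\setminus F)^2\\
&=\sum_{|F|=r}t_F\,V(F)^2\Big(\sum_{W\supset F}u(W)V(W\setminus F)\Big)^2,
\end{align*}
which is the desired formula by (\ref{hat}). The last statement follows because
the squarefree monomials $t_F$ are linearly independent over the field of squares
$\FF(t_1^2,\dots,t_n^2)$.
\end{proof}

\begin{theorem}\label{vanish}
Let $\Gamma$ be a $d$-unobstructed complex on $[n]$. Then, over $L$, one has
$Q^e_k(\Gamma;\varphi_0,\dots,\varphi_d)=0$ for all $0\leq k<\frac d2$.
\end{theorem}

\begin{proof}
An element of the dual space is a function $z\in C_{d-k}$, supported on $\Gamma$,
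such that
\begin{equation}\label{dual}
\partial_0z=\dots=\partial_kz=0\quad\text{and}\quad
\partial_{d-k}\cdots\partial_{k+1}z=0.
\end{equation}
We will show that $z=0$. The forms $\varphi_0,\dots,\varphi_k$ are part of a basis
of $E_1$. Writing $z$ in the basis dual to the monomials in that basis, we see
from the first condition that $z=\partial_k\cdots\partial_0u=u^{(d-k)}$ for some
$u\in C_{d+1}$. The function $u$ need not be supported on $\Gamma$. However,
$u^{(m)}$ is supported on $\Gamma$ for $m\leq d-k$, and the second condition
says that $u^{(m)}=0$ for $m\leq k$.

If $[F,G]$ occurs in $c(u,u)$, then $|F|,|G|\geq k+1$. Since $|F|+|G|=d+1$, this
gives $|F|,|G|\leq d-k$, and hence $F,G\in\Gamma$. So $c(u,u)$ is an invariant
cycle of $D(\Gamma)$. Lemma \ref{fan} and Proposition \ref{identity} give
$u^{(r)}=0$, where $r=\lceil\frac d2\rceil$.

\smallskip
\textit{Case 1}: Suppose $d=2k+1$. Then $r=d-k$, so $z=u^{(r)}=0$.

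\smallskip
\textit{Case 2}: Suppose $d>2k+1$ and $z\neq0$. Let $m$ be the least integer with
$u^{(m)}\neq0$, and put $m'=d-m+1$. We have $r<m\leq d-k$, so $1\leq m'<m$. By the
choice of $m$, the function $u^{(m)}$ is annihilated by
$\partial_0,\dots,\partial_{m'}$. Choose $F$ with $u^{(m)}(F)\neq0$ and a subset
$\sigma\subset F$ with $|\sigma|=m-m'$. Define $z'\in C_{m'}$ by
$$z'(G)=\begin{cases}u^{(m)}(G\cup\sigma),&\text{if }G\cap\sigma=\emptyset,\\
0,&\text{otherwise.}\end{cases}$$
Then $z'$ is nonzero, is supported on $\lk_\Gamma(\sigma)$, and is annihilated by
$\partial_0,\dots,\partial_{m'}$. Since $d-|\sigma|=2m'-1$, Lemma \ref{link} says
that $\lk_\Gamma(\sigma)$ is $(2m'-1)$-unobstructed. Now $z'$ satisfies
(\ref{dual}) with $(d,k)$ replaced by $(2m'-1,m'-1)$. By Case 1 we get $z'=0$, a
contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
By Lemma \ref{link} we have $\dim\Gamma\leq d-1$. Theorem \ref{vanish} and
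Proposition \ref{compare} show that all $Q^e_k(\Gamma;\varphi_0,\dots,\varphi_d)$
and $Q^s_k(\Gamma;\theta_0,\dots,\theta_d)$ vanish over $L$. By Remark
\ref{special}, the spaces $Q^e_k$ and $Q^s_k$ vanish for generic forms over every
infinite field of characteristic $0$ or $2$. Lemma \ref{criterion} gives both
inclusions. The last statement follows from Proposition \ref{embed}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{charact}]
A simplicial sphere $\Gamma$ is Cohen--Macaulay over every field, so
$\Delta(\Gamma)$ is pure (see \cite[Lemma 4.9]{M}). Its $h$-vector is symmetric by
the Dehn--Sommerville equations, and $\Delta(\Gamma)\subset\Delta(n,d)$ by Theorem
\ref{main1}. Conversely, \cite[Theorem 1.4]{M} states that every shifted complex
with these properties is $\Delta(\Gamma)$ for a squeezed sphere $\Gamma$.
\end{proof}

\begin{rem}
For $d=2k+1$, Theorem \ref{vanish} says that
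$L\{\Gamma\}_{k+1}=\sum_{j=0}^{k+1}\varphi_j\wedge L\{\Gamma\}_k$. Hence every
$(2k+1)$-unobstructed complex on $[n]$ satisfies the Gr\"unbaum--Kalai--Sarkaria
inequality
$$f_k(\Gamma)\leq(k+2)f_{k-1}(\Gamma).$$
For PL embeddings in $\RR^{2k}$ this is due to Adiprasito \cite{A}; see \cite{HNS}
for a recent account. For $k\geq3$, his result extends to topological embeddings
by Lemma \ref{vKSW} below. Our argument also covers topological embeddings of
$2$-complexes in $\RR^4$, and it needs only the mod $2$ obstruction.
\end{rem}

\section{Odd characteristic}

Fix an odd prime $p$, an integer $k\geq3$, and an infinite field $K$ of
characteristic $p$. Let $d=2k+1$. We will take a $2k$-manifold whose homology
differs from that of a sphere only by $p$-torsion. The van Kampen obstruction does
not detect this torsion, but the face rings over $K$ do.

\begin{lemma}\label{manifold}
There is a closed connected combinatorial $2k$-manifold $M$ such that, for $i<2k$,
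the group $\tilde H_i(M;\ZZ)$ is $\ZZ/p$ if $i\in\{k-1,k\}$ and is $0$ otherwise.
\end{lemma}

\begin{proof}
Let $P$ be a $k$-dimensional polyhedron obtained by attaching a $k$-cell to
$S^{k-1}$ by a PL map of degree $p$. Embed $P$ piecewise linearly in $S^{2k+1}$ by
general position, and let $M$ be the boundary of a regular neighborhood. The
Mayer--Vietoris sequence and Alexander duality give
$\tilde H_i(M;\ZZ)\cong\tilde H_i(P;\ZZ)\oplus\tilde H^{2k-i}(P;\ZZ)$ for $i<2k$.
\end{proof}

Fix such an $M$, with vertex set $[n]$, and write $h_i=h_i(M)$ and
$\beta_i=\dim_K\tilde H_i(M;K)$. Then $M$ is an $\FF$-homology sphere, so it
satisfies the Dehn--Sommerville equations. Thus
\begin{equation}\label{data}
h_k=h_{k+1},\qquad \beta_i=0\ \text{ for }i\leq k-2,\qquad \beta_{k-1}=1.
\end{equation}
Let $X$ be the $k$-skeleton of $M$. We need two results from PL topology. For the
first, see \cite{FKT} and, for this formulation, \cite{Me}.

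\begin{lemma}[van Kampen, Shapiro, Wu]\label{vKSW}
Let $Z$ be a finite complex of dimension $k\geq3$, and let
$\tilde Z=\{(x,y)\in|Z|^2:x\neq y\}$, with the involution $\tau$ which exchanges
$x$ and $y$. Then $Z$ has a PL embedding in $\RR^{2k}$ if and only if the
generator of $H^{2k}(\RR P^\infty;\ZZ)\cong\ZZ/2$ pulls back to $0$ under the map
$\tilde Z/\tau\to\RR P^\infty$ classifying the double cover.
\end{lemma}

\begin{lemma}[Adiprasito--Pat\'akov\'a \cite{AP}]\label{fary}
If a finite simplicial complex has a PL embedding in a PL manifold, then it is a
subcomplex of some triangulation of that manifold.
\end{lemma}

\begin{proposition}\label{sphere}
The complex $X$ is a subcomplex of a simplicial $2k$-sphere.
\end{proposition}

\begin{proof}
Remove from $|M|$ a point in the interior of a facet. The resulting open manifold
$M_0$ contains $|X|$ and is $\FF$-acyclic. Let $Y$ be the complement of the
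diagonal in $M_0\times M_0$. By Poincar\'e--Lefschetz duality,
$$H_i(M_0\times M_0,Y;\FF)\cong H_c^{4k-i}(M_0;\FF)\cong H_{i-2k}(M_0;\FF).$$
Hence $Y$ has the $\FF$-homology of $S^{2k-1}$, and (\ref{gysin}) gives
$H^{2k}(Y/\tau;\FF)=0$.

The space $Y/\tau$ is the complement of a subpolyhedron in a compact polyhedron,
the symmetric square of $|M|$. So the group $H=H^{2k}(Y/\tau;\ZZ)$ is finitely
generated. Since $H/2H$ embeds in $H^{2k}(Y/\tau;\FF)=0$, the group $H$ is finite
of odd order. Therefore the generator of $H^{2k}(\RR P^\infty;\ZZ)$ pulls back to
$0$ on $Y/\tau$, and hence also on its subspace $\tilde X/\tau$. By Lemma
\ref{vKSW}, $X$ has a PL embedding in $\RR^{2k}\subset S^{2k}$. Now apply Lemma
\ref{fary}.
\end{proof}

We turn to the face rings of $M$. Schenzel's formula \cite{Sc} states that, for
every linear system of parameters $y_1,\dots,y_d$ of $K[M]$ and $0\leq s\leq d$,
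$$\dim_K\big(K[M]/(y_1,\dots,y_d)\big)_s
=h_s+\binom ds\sum_{i=0}^{s-2}(-1)^{s-i}\beta_i.$$
By (\ref{data}), this becomes
\begin{equation}\label{schenzel}
\dim_K\big(K[M]/(y_1,\dots,y_d)\big)_s=
\begin{cases}h_s,&\text{if }s\leq k,\\
h_k+\binom d{k+1},&\text{if }s=k+1.\end{cases}
\end{equation}
Part (i) of the next statement is a comparison of middle degrees of the kind used
by Novik and Swartz \cite{NS} for K\"uhnel's conjecture.

\begin{proposition}\label{nonzero}
For arbitrary linear forms $y_i\in S_1$ and $\xi_i\in E_1$, one has
\begin{itemize}
\item[(i)] $\big(K[M]/(y_1,\dots,y_{d+1})\big)_{k+1}\neq0$;
\item[(ii)] $\big(K\{M\}/(\xi_1,\dots,\xi_{k+2})\big)_{k+1}\neq0$.
\end{itemize}
\end{proposition}

\begin{proof}
By Remark \ref{special} we may assume that the forms are generic. Then
$y_1,\dots,y_d$ is a linear system of parameters. By (\ref{schenzel}),
multiplication by $y_{d+1}$ from degree $k$ to degree $k+1$ is not surjective.
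This proves (i).

For (ii), let $a_s(j)$ be the number of $s$-element faces of $\Delta^e(M)$ which
are disjoint from $[j]$. By (\ref{avoid}), we have to show that $a_{k+1}(k+2)>0$.
For $j\geq1$, let $\varepsilon_s(j)$ be the number of $(s-1)$-element faces $G$ of
$\Delta^e(M)$ such that $G\cap[j]=\emptyset$ and $G\cup\{j\}\notin\Delta^e(M)$. In
particular $\varepsilon_0(j)=0$. Counting the faces with least element $j$ gives
$$a_s(j-1)-a_s(j)=a_{s-1}(j)-\varepsilon_s(j).$$
Also $\sum_sa_s(0)x^s=\sum_ih_ix^i(1+x)^{d-i}$. Solving the recursion, we obtain
the identity of power series
\begin{equation}\label{series}
\sum_sa_s(b)x^s=\sum_ih_ix^i(1+x)^{d-i-b}
+\sum_{j=1}^b(1+x)^{j-1-b}\sum_s\varepsilon_s(j)x^s
\end{equation}
for $0\leq b\leq d$.

We show by induction on $s$ that
\begin{equation}\label{nodefect}
\varepsilon_s(j)=0\qquad\text{for }1\leq s\leq k\text{ and }1\leq j\leq d-s+1.
\end{equation}
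Take $b=d-s+1$ in (\ref{series}). By the induction hypothesis, the coefficient of
$x^s$ gives
$$a_s(d-s+1)=h_s+\sum_{j=1}^{d-s+1}\varepsilon_s(j).$$
On the other hand, choose distinct $t_1,\dots,t_n\in K$ and form $A$ and $B_s$ for
$M$ as in \S 2. Since $V(F)\neq0$ for every facet $F$, the forms
$\theta_0,\dots,\theta_{d-1}$ are a linear system of parameters of $K[M]$ (see
\cite[Lemma III.2.4]{St}). Then (\ref{avoid}), Remark \ref{special}, Proposition
\ref{compare} and (\ref{schenzel}) give
$$a_s(d-s+1)\leq\dim_KB_s=\dim_KA_s=h_s.$$
As all $\varepsilon_s(j)$ are nonnegative, (\ref{nodefect}) follows.

Now take $b=k+2=d-k+1$ in (\ref{series}). The coefficient of $x^{k+1}$ in
$\sum_ih_ix^i(1+x)^{k-1-i}$ is $h_{k+1}-h_k=0$. So (\ref{nodefect}) gives
$$a_{k+1}(k+2)=\sum_{j=1}^{k+2}\varepsilon_{k+1}(j)\geq\varepsilon_{k+1}(1).$$
By a theorem of Bj\"orner and Kalai \cite{BK}, $\beta_i$ is the number of
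$(i+1)$-element faces $G\in\Delta^e(M)$ with $G\cup\{1\}\notin\Delta^e(M)$. Hence
$\varepsilon_{k+1}(1)=\beta_{k-1}=1$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $\Sigma$ be a simplicial $2k$-sphere on $[N]$ containing $X$, as in
Proposition \ref{sphere}. Its construction does not involve $K$. The face rings of
$X$ and $M$ agree in degrees at most $k+1$, and the face rings of $X$ are graded
quotients of those of $\Sigma$. Therefore both statements of Proposition
\ref{nonzero} hold with $\Sigma$ in place of $M$.

The first of them says that $\omega:A_k\to A_{k+1}$ is never surjective. Since
$\Sigma$ is a sphere, $\dim_KA_k=h_k(\Sigma)=h_{k+1}(\Sigma)=\dim_KA_{k+1}$, so
this map is not injective either. This proves (ii).

The second, together with (\ref{avoid}), gives a face $F\in\Delta^e(\Sigma)$ with
$|F|=k+1$ and $F\cap[k+2]=\emptyset$. A $d$-set containing $F$ omits two elements
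$j<j'$ of $[k+2]$. Since $j'\in[j+1,d-j+2]$, such a set is not admissible. Hence
$F\notin\Delta(N,d)$, which proves (i).
\end{proof}

\begin{rem}
In odd characteristic, Murai's theorem is not a consequence of Theorem
\ref{main1}, and Theorem \ref{main2} shows that it cannot be extended to all
spheres. Our counterexamples have even dimension at least $6$, and we do not
determine the least dimension in which a counterexample exists. We also do not
know whether (\ref{KS}) holds in characteristic $0$ for rational homology spheres
which are not $\FF$-homology spheres.
\end{rem}

\end{document}
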